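\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs,algorithm,algpseudocode,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\ip}[1]{\langle #1\rangle}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\Var}{Var}

\title{Beyond $1/T$ Convergence:\\ Uncoupled Learning in General Games at Rate $T^{-3/2}$\\ via Pooled Multiplicative Weights Update}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Piliouras, Sim and Skoulakis showed that uncoupled dynamics with a non-uniform averaging rule reach a coarse correlated equilibrium (CCE) at rate $O(nV\log m\log T/T)$, in games with $n$ players, $m$ actions and payoffs in $[0,V]$. The best rate known today is $O(\sqrt n\,V\log m/T)$. We improve the exponent of $T$. When players see only their own payoff vectors, we obtain the rate $V(n\log(mT))^{O(q)}/T^{3/2}$ in every game. Here $q\le n$ is the number of strongly connected components of the graph of payoff dependencies, and $q=1$ in generic games. When players can also read the announced strategies, we give deterministic polynomial-time dynamics whose exponential moving average is an $O(Vn^{7/2}\log^{5/2}m\,\log^7T/T^{3/2})$-approximate CCE in every game. By known lower bounds, the exponent $3/2$ is optimal among rates that are polylogarithmic in $m$. It had previously been attained only in two-player zero-sum games, by a centralized algorithm.
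\end{abstract}

\section{Introduction}

Online learning lets a group of players find a \textit{Coarse Correlated Equilibrium} (CCE) of a game that none of them knows. We study how fast this can happen under the protocol of \textit{uncoupled online learning dynamics} used by Piliouras, Sim and Skoulakis \cite{PSS}:
\begin{enumerate}
\item All payoffs are initially unknown to all players.
\item In every round $t$, player $i$ announces a mixed strategy $x_i^t$.
\item Player $i$ is then told the expected payoff of each of its actions against $x_{-i}^t$.
\item Player $i$ computes its next strategy from the payoff vectors it has received.
\end{enumerate}

The time-average of Multiplicative Weights Update (MWU) converges at rate $T^{-1/2}$ \cite{CL}, and that of its optimistic variant at rate $\log^4T/T$ \cite{DFG}. The Clairvoyant MWU (CMWU) dynamics of \cite{PSS}, later identified with Nemirovski's conceptual prox method \cite{FKLL}, reach $\log T/T$ by averaging a sparse subsequence of play. Time-averages caught up with this rate in \cite{FAL,SPF}, and the last logarithm was removed in 2026 \cite{LFO,ALM}. The state of the art is $O(\sqrt n\,V\log m/T)$, due to Soleymani and Piliouras \cite{SP} and matched by Ha and Luo \cite{HL}.

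\medskip\noindent\textbf{Self-Play and the $1/T$ Barrier}

Time-averages cannot beat $1/T$. A player with one action worth $V$ and one worth $0$ loses $V/2$ in the first round for one of the two labelings, and never recovers the loss. In self-play, however, the goal is the equilibrium, and \cite{PSS} proposed treating the rule that deduces it from the play as part of the design. There is room to exploit this freedom. Karmarkar, O'Carroll and Sidford \cite{KOS25,KOS26} solve two-player zero-sum games to accuracy $\tilde O(T^{-3/2})$ with $T$ matrix-vector products. Their method is centralized and relies on the game being bilinear and monotone. General games have neither property.

\medskip\noindent\textbf{Our Contribution and Results}

\begin{itemize}
\item We introduce \textit{Pooled MWU} (PMWU). We use it to compute an $\epsilon$-approximate CCE of any game with $\tilde O(n^{7/3}(V/\epsilon)^{2/3})$ evaluations of the payoff vectors (Theorem~\ref{t:solver}).
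\item If players can read the announced strategies, as in the notion of uncoupledness of Hart and Mas-Colell \cite{HM}, this gives deterministic polynomial-time dynamics with rate $\tilde O(n^{7/2}V/T^{3/2})$. The deduction rule is a fixed exponential moving average (Theorem~\ref{t:public}).
\item Our main theorem obtains the exponent $3/2$ in every game under the four-step protocol above, in which players see only their own payoff vectors (Theorem~\ref{t:main}).
\end{itemize}
Table~\ref{table} compares these rates with earlier ones.

\begin{table}[t]
\centering\small
\caption{Rates of convergence to CCE for $V=1$. The number $q$ is defined in Definition~\ref{d:block}.}\label{table}
\renewcommand{\arraystretch}{1.25}
\begin{tabular}{@{}llll@{}}
\toprule
\textbf{Update Rule}&\textbf{Deduction Rule}&\textbf{Rate}&\textbf{Game Type}\\\midrule
Optimistic MWU \cite{DFG}&Time-average&$n\log m\log^4T/T$&General-sum\\
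CMWU \cite{PSS}&Sparse average&$n\log m\log T/T$&General-sum\\
ECHO-OFTRL \cite{LFO}&Time-average&$n^{21}\log^4m/T$&General-sum\\
HOOD \cite{ALM}&Time-average&$n^3\log^2m/T$&General-sum\\
MORM \cite{SP}, CAOH \cite{HL}&Time-average&$\sqrt n\log m/T$&General-sum\\
Prox multi-point \cite{KOS26}&Centralized&$\mathrm{polylog}(mT)/T^{3/2}$&2-player zero-sum\\\midrule
\textbf{Theorem \ref{t:public}} (public play)&Moving average&$n^{7/2}\log^{5/2}m\log^7T/T^{3/2}$&General-sum\\
\textbf{Theorem \ref{t:main}}&Same, block by block&$(n\log(mT))^{O(q)}/T^{3/2}$&General-sum\\\bottomrule
\end{tabular}
\end{table}

\begin{remark}[Optimality]
Kornowski and Shamir \cite{KS} prove the following for every large $T$ and every deterministic algorithm making $T$ queries $(p,w)\mapsto(p^\top A,Aw)$. There is a matrix $A$ of size $\mathrm{poly}(T)$, with entries in $[-1,1]$, for which $\max_{\norm w_1\le1}\min_a(Aw)_a=\Omega(T^{-3/2}/\sqrt{\log T})$, while the algorithm's output has $\min_a(Aw)_a\le0$. In the zero-sum game $(A,-A)$, the marginals of an $\epsilon$-approximate CCE are $2\epsilon$-optimal. Hence no rate that is polylogarithmic in $m$ has an exponent above $3/2$, whatever the deduction rule. Wu and Fang \cite{WF} prove a lower bound with the same exponent for randomized algorithms. If $\mathrm{poly}(n,m)$ queries are affordable, ellipsoid methods \cite{PR} do better. Like \cite{PSS}, we are concerned with bounds that are nearly independent of $m$.
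\end{remark}

\begin{remark}[Costs]
Our dependence on $n$ and $\log m$ is worse than in \cite{SP,HL}. The improvement begins when $T$ exceeds a polynomial in these quantities, whose degree is $O(q)$ in Theorem~\ref{t:main}. As with CMWU, there is no guarantee against adversaries. Finally, Theorem~\ref{t:main} passes messages through exact real-valued payoff vectors. The protocol of \cite{PSS} permits this, but models that limit storage \cite{DDK} or precision do not, so that theorem is information-theoretic. Theorems~\ref{t:solver} and~\ref{t:public} do not pack messages into digits.
\end{remark}

\noindent\textbf{The Philosophy and Design of PMWU}

The players simulate about $T^3$ small steps of MWU on a model of the game, and use the $T$ real rounds to correct the model. This works if the simulated path moves little at every time scale. PMWU enforces that by keeping its cumulative regret in several accounts, which it averages on a dyadic schedule. The path then splits into about $T$ segments of radius about $T^{-1/2}$. Each segment is summarized by two mirror-image profiles, chosen so that second-order errors cancel across segments. No fixed point or proximal subproblem is solved, so monotonicity is not needed.

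Three ideas come from \cite{KOS25,KOS26}, the closest earlier work: learning the payoffs in local norms against a Frobenius potential, splitting the model dyadically, and regularizing toward several past iterates. Pooling is a dual form of the last. Online learning of a Jacobian also appears in \cite{JM}. Slowing down a player whose regret is very negative is the principle of cautious optimism \cite{FAL,SPF}. We also use classical tools: the Widrow--Hoff update \cite{CLW}, antithetic pairs, the greedy form of Maurey's sampling argument, Smolyak's sparse grids \cite{Sm}, and communication through play \cite{HaMa,DDK}.

\section{Preliminaries \& Model}

\subsection{Normal Form Games}

Player $i\in[n]$ has a set $\mathcal S_i$ of at most $m$ actions, where $m\ge2$, and a payoff tensor $A_i:\mathcal S=\prod_j\mathcal S_j\to[0,V]$. Auxiliary games may have negative payoffs. A game has \textit{magnitude} $L$ if $|A_i|\le L$ for all $i$. A mixed profile $x$ induces the product distribution $\mu_x$ and the payoff vectors $v_i(x)$, where $v_{ia}(x)=\sum_s\mu_x(s)A_i(a,s_{-i})$. A \textit{query} at $x$ returns $v_1(x),\dots,v_n(x)$. For a signed measure $\mu$ on $\mathcal S$, let
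\[r_{ia}(\mu)=\sum_s\mu(s)\big(A_i(a,s_{-i})-A_i(s)\big).\]
Then $r_i(\mu_x)=v_i(x)-\ip{x_i,v_i(x)}\one$ and $|r_{ia}(\mu)|\le2L\norm\mu_1$.

\begin{definition}
A distribution $\mu$ is an \textit{$\epsilon$-approximate CCE} if $r_{ia}(\mu)\le\epsilon$ for all $i$ and $a$.
\end{definition}

Unmarked norms are Euclidean or Frobenius. Square roots, squares and products $\odot$ of vectors are taken entrywise. All constants in $O(\cdot)$ are absolute. For distributions $p,p'$ and profiles $x,y$, put
\[H(p,p')=\norm{\sqrt p-\sqrt{p'}},\qquad\norm e_p=\norm{\sqrt p\odot e},\qquad d(x,y)^2=n\sum_iH(x_i,y_i)^2.\]
The function $d$ is a metric, and $d^2$ is convex in each argument. We use the standard inequalities
\begin{gather}
H(\mu_x,\mu_y)\le d(x,y),\qquad\norm{\mu_x-\mu_y}_1\le\sum_i\norm{x_i-y_i}_1\le2\sum_iH(x_i,y_i)\le2d(x,y),\label{e:hell}\\
\norm e_p\le\norm e_{p'}+H(p,p')\norm e_\infty,\qquad|\ip{p-p',e}|\le H(p,p')\big(\norm e_p+\norm e_{p'}\big).\label{e:local}
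\end{gather}

\begin{definition}
The \textit{variation} $\Var$ of a finite sequence in a metric space is the maximum, over its subsequences, of the sum of squared distances between consecutive terms. We use the metric $H$ for strategies, $d$ for profiles, and $\norm\cdot$ for vectors and matrices.
\end{definition}

Given an integer parameter $\ell\ge2$, we write throughout
\[B=(\ell+1)\ln m+3,\qquad\Lambda=8n^2\ell^2B.\]
A distribution is \textit{regular} if it is given as $\frac1R\sum_{t=1}^R\mu_{x^t}$ with $R<2^\ell$ and $\Var(x^1,\dots,x^R)\le\Lambda$. In Section~\ref{s:pmwu}, $n$ may be any upper bound on the number of players.

\subsection{Uncoupled Online Learning Dynamics in Games}

Each player knows its own index and action set, the parameters $n,m,V$, and the horizon $T\ge10$. We say that play is \textit{public} if, in addition to its payoff vectors, each player may use the strategies announced by the others.

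Let $\beta=4\ln T/T$. The \textit{moving average} of the play $x^1,\dots,x^T$ is
\[\hat\mu=\sum_{t=1}^T\alpha_t\mu_{x^t},\qquad\alpha_1=(1-\beta)^{T-1},\qquad\alpha_t=\beta(1-\beta)^{T-t}\quad(t\ge2).\]
The weights sum to one and do not depend on the game.

\begin{definition}\label{d:block}
Draw an edge $j\to i$, for $j\ne i$, if $A_i(s)$ depends on $s_j$. The strongly connected components of this graph are the \textit{blocks}, and $q$ is their number. The \textit{blockwise moving average} $\hat\mu^\otimes$ is the product of the marginals of $\hat\mu$ on the blocks.
\end{definition}

To sample from $\hat\mu^\otimes$, each block draws a round from $\alpha$ and replays it. If every player has at least two actions, then $q=1$ outside a null set of games, and in that case $\hat\mu^\otimes=\hat\mu$.

\section{Pooled MWU}\label{s:pmwu}

Let $\Phi(\theta)=\ln\sum_ae^{\theta_a}$, so that $\nabla\Phi$ is the softmax map. Algorithm~\ref{a:pmwu} is the update rule of one player. The four lemmas of this section are proved in the Appendix.

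\begin{algorithm}[H]
\caption{Pooled MWU}\label{a:pmwu}
\begin{algorithmic}[1]
\State $\lambda\gets1$, $\tau\gets0$, $\theta_0,\dots,\theta_\ell\gets0$. The current strategy is always $\nabla\Phi(\theta_0)$.
\For{each input vector $g$}
\State $\tau\gets\tau+1$ and $\theta_0\gets\theta_0+\lambda g$
\State Replace each of $\theta_0,\dots,\theta_{k+1}$ by their mean, where $2^k$ is the largest power of $2$ dividing $\tau$
\State \textbf{if} $\sum_{j=0}^\ell\Phi(\theta_j)\le-2B$ \textbf{then} $\lambda\gets\lambda/2$, $\tau\gets0$, $\theta_0,\dots,\theta_\ell\gets0$
\EndFor
\end{algorithmic}
\end{algorithm}

Let $p^s$ be the strategy after $s$ inputs. We call $g^1,\dots,g^t$ \textit{admissible} if $t<2^\ell$ and
\[\max_{s\le t}\norm{g^s}_\infty\le1,\qquad\sum_{s\le t}\norm{g^s}_{p^{s-1}}^2\le1,\qquad\Big|\sum_{s\le t'}\ip{p^{s-1},g^s}\Big|\le1\ \text{ for all }t'\le t.\]

\begin{lemma}\label{l:pmwu}
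If $g^1,\dots,g^t$ are admissible, then every coordinate of $\sum_{s\le t}g^s$ is at most $B$, and $\Var(p^0,\dots,p^t)\le8\ell^2B$.
\end{lemma}

In particular, if every player's inputs are admissible, the sequence of profiles has variation at most $\Lambda$.

\subsection{Prediction and Compression via Bounded Variation}

A target of small variation can be tracked online. For $1\le j<2^\ell$, let $P(j)$ consist of $j$ and the positive integers obtained from it by repeatedly deleting the lowest binary $1$. Thus $|P(j)|\le\ell$.

\begin{lemma}\label{l:reg}
Let $Y_j=\Theta_jU_j+\xi_j$ for $j=1,\dots,N<2^\ell$, where all terms are matrices and $\norm{U_j}\le2D$. Keep matrices $M'_p$, initially zero. At step $j$, set $M_j=\sum_{p\in P(j)}M'_p$, observe $(U_j,Y_j)$, and add $(Y_j-M_jU_j)U_j^\top/(4\ell D^2)$ to every $M'_p$ with $p\in P(j)$. Then
\[\sum_j\norm{Y_j-M_jU_j}^2\le8\ell^2D^2\Var(0,\Theta_1,\dots,\Theta_N)+4\sum_j\norm{\xi_j}^2.\]
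\end{lemma}

A path of small variation can also be compressed. Fix $D\in(0,1]$. A \textit{segment} $I$ is a nonempty list of profiles, all within distance $D$ of its first entry $z$. Write $\E$ for the average over $x\in I$, and let $\bar x=\E x$. The \textit{mirror pair} of $x\in I$ is $x^\pm=\bar x\pm h$, where
\[h_i=\frac{\min(x_i-\bar x_i,\ \bar x_i)+\kappa_i\bar x_i}{1+\kappa_i},\qquad\kappa_i=\sum_a(x_{ia}-2\bar x_{ia})_+.\]
Put $\pi(x)=(\mu_{x^+}+\mu_{x^-})/2$.

\begin{lemma}\label{l:pair}
Both $x^+$ and $x^-$ are mixed profiles, and $\sum_i\norm{x_i^+-x_i}_1=O(D^2)$. There are explicit vectors $\psi(x)\in\mathbb R^{\mathcal S}$ with $\norm{\psi(x)}=O(D^2)$ and
\[\big\lVert\pi(x)-\E\mu-\sqrt{\mu_z}\odot(\psi(x)-\E\psi)\big\rVert_1=O(D^3).\]
In particular, $\norm{\pi(x)-\E\mu}_1=O(D^2)$.
\end{lemma}

\begin{lemma}\label{l:bal}
Let $I_1,\dots,I_N$ be segments of length at most $w$, with $N\le3\Lambda/D^2$ and $N<2^\ell$. Suppose their first entries have variation at most $\Lambda$. Let $c^j:I_j\to\mathbb R^n$ be scores of norm $O(D^2)$. There is a deterministic rule that selects $x^{*j}\in I_j$, using only the first $j$ segments and scores, such that
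\[\Big\lVert\sum_j|I_j|\big(c^j(x^{*j})-\E_jc^j\big)\Big\rVert+\Big\lVert\sum_j|I_j|\big(\pi(x^{*j})-\E_j\mu\big)\Big\rVert_1=O(w\ell\Lambda D).\]
\end{lemma}

\begin{corollary}\label{c:comp}
For every regular $\nu$ and every $D\in(0,1]$, one can compute a mixture of at most $6\Lambda/D^2$ product distributions at $\ell_1$-distance $O(\ell D^3)$ from $\nu$.
\end{corollary}
\begin{proof}
If $R\le\Lambda/D^2$, take $\nu$ itself. Otherwise let $w=\lceil RD^2/\Lambda\rceil\le2RD^2/\Lambda$. Scan the sequence, starting a new segment when the current one has $w$ entries or the next profile is farther than $D$ from its first entry. This gives at most $R/w+\Lambda/D^2+1\le3\Lambda/D^2$ segments. Apply Lemma~\ref{l:bal} with zero scores and divide by $R$.
\end{proof}

\subsection{Simulating PMWU with Few Queries}

We treat a game $\Gamma=\Gamma^1+\dots+\Gamma^K$ whose summands are queried separately. The case $K>1$ is needed only for games with several blocks. Let $\delta\in(0,1]$, and let $\Gamma^k$ have magnitude $L_k\in[\delta^3,1]$. With a small absolute constant $c_0>0$, set
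\[R=\lceil\Lambda\delta^{-6}\rceil,\qquad\gamma=\frac{c_0}{K\sqrt n\,\ell\,\delta^3R},\qquad D_k=\delta L_k^{-1/3}\in[\delta,1],\qquad w_k=\Big\lceil\frac{RD_k^2}\Lambda\Big\rceil\le\frac{2RD_k^2}\Lambda.\]
Each summand has its own segments, its own copy of the rule of Lemma~\ref{l:bal}, and one copy of the predictor of Lemma~\ref{l:reg} for each player. We describe the two operations on its segments, dropping the index $k$.

\medskip\noindent\textit{Opening a segment at $z$.} Query $z$. This profile will be fully mixed, since it comes from PMWU. Let $M_i$ be the current matrix of player $i$'s predictor, and define
\[\phi_i(x)=\sqrt{\mu_{x_{-i}}}-\sqrt{\mu_{z_{-i}}},\qquad\hat v_i(x)=v_i(z)+\mathrm{clip}\big(M_i\phi_i(x)/\sqrt{z_i}\big).\]
The division is entrywise, and $\mathrm{clip}$ truncates each entry to $[-2LD,2LD]$. Also put
\begin{gather*}
\hat r_i(x)=\hat v_i(x)-\ip{x_i,\hat v_i(x)}\one,\\
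Y_i(x)=\sqrt{z_i}\odot(v_i(x)-v_i(z)),\qquad\hat Y_i(x)=\sqrt{z_i}\odot(\hat v_i(x)-v_i(z)).
\end{gather*}

\noindent\textit{Closing a segment $I$.}
\begin{enumerate}
\item Let $c_i(x)=\ip{x_i-\bar x_i,\hat v_i(x)-\E\hat v_i}$. By \eqref{e:hell}, $\norm{c(x)}=O(LD^2)$. Select $x^*\in I$ by Lemma~\ref{l:bal} with score $c/L$, and let $x^\pm$ be its mirror pair.
\item Let $x^\circ\in I$ maximize $\sum_i\norm{M_i\phi_i(x)-\hat Y_i(x)}^2$. Query $x^*,x^\circ,x^+$ and $x^-$.
\item Update player $i$'s predictor with the three-column matrices
\[U=\big[\phi_i(x^*),\ \phi_i(x^\circ),\ \E\phi_i\big],\qquad Y=\big[Y_i(x^*),\ Y_i(x^\circ),\ \tilde Y_i\big],\]
where $\tilde Y_i=(Y_i(x^+)+Y_i(x^-))/2$.
\item Give player $i$'s copy of PMWU the \textit{correction} $\gamma|I|\big(r_i(\pi(x^*))-\E\hat r_i\big)$ as input.
\end{enumerate}

\begin{algorithm}[H]
\caption{Simulated PMWU}\label{a:sim}
\begin{algorithmic}[1]
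\State Start one copy of Algorithm~\ref{a:pmwu} per player. Let $x$ always denote their current profile.
\For{$t=1,\dots,R$}
\While{the open segment of some $\Gamma^k$ has $w_k$ entries or first entry farther than $D_k$ from $x$}
\State Close that segment
\EndWhile
\State Open a segment at $x$ for every summand that has none open
\State Set $x^t\gets x$ and append it to all $K$ open segments
\State Give each player $i$ the input $\gamma\sum_k\hat r_i^k(x^t)$\label{line:small}
\EndFor
\State Close all open segments and return $\nu=\frac1R\sum_t\mu_{x^t}$
\end{algorithmic}
\end{algorithm}

\begin{theorem}\label{t:solver}
Suppose $(K+1)R<2^\ell$. Algorithm~\ref{a:sim} makes at most $15\Lambda/D_k^2$ queries to $\Gamma^k$. Its output $\nu$ is regular and is an $O(K\sqrt n\,\ell B\delta^3)$-approximate CCE of $\Gamma$.
\end{theorem}

\begin{proof}
Each player receives at most $(K+1)R$ inputs. We show by induction on $t$ that the first $t$ inputs of every player are admissible. Assume this for $t-1$. By Lemma~\ref{l:pmwu}, the profiles held before the $t$-th input have variation at most $\Lambda$.

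Fix a summand, and let $I_1,\dots,I_N$ be its segments whose corrections are among the first $t$ inputs. Let $z^j$ be the first entry of $I_j$, and let $y^j$ be the profile held just before its correction. The profiles $z^1,y^1,z^2,y^2,\dots$ occur in this order, so $\sum_jd(z^j,y^j)^2\le\Lambda$. Every segment is full, or has $d(z^j,y^j)>D$, or is the last one. With $\rho_j=D+d(z^j,y^j)$, we get
\begin{equation}\label{e:count}
N\le R/w+\Lambda/D^2+1\le3\Lambda/D^2,\qquad\sum_j\rho_j^2\le8\Lambda.
\end{equation}
In particular, Lemma~\ref{l:bal} applies to these segments.

\medskip\noindent\textit{Step 1: prediction errors.} For one segment, put
\[\tilde v_i=\tfrac12\big(v_i(x^+)+v_i(x^-)\big),\qquad e_i^*=v_i(x^*)-\hat v_i(x^*),\qquad\bar e_i=\tilde v_i-\E\hat v_i.\]
By \eqref{e:hell}, every $x\in I$ has $\norm{\phi_i(x)}\le D$ and $\norm{v_i(x)-v_i(z)}_\infty\le2LD$. By Lemma~\ref{l:pair}, $\norm{\tilde v_i-\E v_i}_\infty=O(LD^2)$. Hence $\norm{e_i^*}_\infty$ and $\norm{\bar e_i}_\infty$ are $O(LD)$.

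View $\Theta=2\sqrt{\mu_z}\odot A_i$ as a matrix with rows indexed by $\mathcal S_i$. The identity $\mu_{x_{-i}}-\mu_{z_{-i}}=2\sqrt{\mu_{z_{-i}}}\odot\phi_i(x)+\phi_i(x)^2$ gives
\[\norm{Y_i(x)-\Theta\phi_i(x)}\le LD^2\quad(x\in I),\qquad\text{and so}\qquad\norm{\tilde Y_i-\Theta\,\E\phi_i}=O(LD^2).\]
Along the segments, $\Var(0,\Theta_1,\dots,\Theta_N)\le4L^2(1+\Lambda)$ by \eqref{e:hell}. Let $F_j^2$ be the sum over all players of the squared error $\norm{Y-MU}^2$ on segment $j$. Lemma~\ref{l:reg} and \eqref{e:count} give
\begin{equation}\label{e:F}
\sum_jF_j^2=O(n\ell^2\Lambda L^2D^2).
\end{equation}

For $x\in I$, the vector $\hat Y_i(x)$ is the projection of $M_i\phi_i(x)$ onto a box containing $Y_i(x)$. So its distances from $Y_i(x)$ and from $M_i\phi_i(x)$ are both at most $\norm{Y_i(x)-M_i\phi_i(x)}$. The first bound gives $\norm{e_i^*}_{z_i}\le F_j$. The second, with the choice of $x^\circ$, gives $\norm{M_i\phi_i(x)-\hat Y_i(x)}\le F_j$ for all $x\in I$. Therefore
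\[\norm{\bar e_i}_{z_i}=\norm{\tilde Y_i-\E\hat Y_i}\le\norm{\tilde Y_i-M_i\E\phi_i}+\E\norm{M_i\phi_i-\hat Y_i}\le2F_j.\]
Put $\mathcal E_j=F_j+LD\rho_j$. By \eqref{e:local}, the local norms of $e_i^*$ and $\bar e_i$ at each of $\bar x_i$, $x_i^*$ and $y_i^j$ are $O(\mathcal E_j)$. By \eqref{e:count} and \eqref{e:F},
\begin{equation}\label{e:E}
\sum_j\mathcal E_j^2=O(n\ell^2\Lambda L^2D^2).
\end{equation}

\noindent\textit{Step 2: one correction.} Fix a player and drop its index. Writing $x^\pm=\bar x\pm h$, the correction for $I=I_j$ is $g_j=\gamma|I|(\bar e-b\one)$, where
\[b=\tfrac12\sum_\pm\ip{x^\pm,v(x^\pm)}-\E\ip{x,\hat v(x)}=\ip{\bar x,\bar e}+\ip{h,v(x^+)-\tilde v}-\E c.\]
Lemma~\ref{l:pair} gives $\norm{h-(x^*-\bar x)}_1=O(D^2)$ and $\norm{v(x^+)-v(x^*)}_\infty=O(LD^2)$. Also $\norm{x^*-\bar x}_1=O(D)$ and $\norm{v(x^*)-\tilde v}_\infty=O(LD)$. Thus
\[\ip{h,v(x^+)-\tilde v}=\ip{x^*-\bar x,v(x^*)-\tilde v}+O(LD^3).\]
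Substituting $v(x^*)-\tilde v=(\hat v(x^*)-\E\hat v)+e^*-\bar e$ yields
\[b=\ip{\bar x,\bar e}+\big(c(x^*)-\E c\big)+\ip{x^*-\bar x,e^*-\bar e}+O(LD^3).\]
All terms after the first are $O(LD^2)$, so
\[\norm{g_j}_\infty=O(\gamma wLD),\qquad\norm{g_j}_{y^j}=O(\gamma w\mathcal E_j).\]
By \eqref{e:local}, both $\ip{y^j-\bar x,\bar e}$ and $\ip{x^*-\bar x,e^*-\bar e}$ are $O(\rho_j\mathcal E_j)$. Since $LD^3\le\rho_j\mathcal E_j$, we obtain
\[\ip{y^j,g_j}=-\gamma|I|\big(c(x^*)-\E c\big)+O(\gamma w\rho_j\mathcal E_j).\]

\noindent\textit{Step 3: admissibility.} Since $LD^3=\delta^3$, the quantity $\omega=\gamma wLD$ is at most $2c_0/(K\sqrt n\,\ell\Lambda)$. So $\norm{g_j}_\infty=O(c_0)$. We sum the other two estimates over $j$, using Lemma~\ref{l:bal} for the scores, and \eqref{e:count}, \eqref{e:E} and Cauchy--Schwarz for the rest:
\[\sum_j\norm{g_j}_{y^j}^2=O(\omega^2n\ell^2\Lambda)=O(c_0^2/K),\qquad\Big|\sum_j\ip{y^j,g_j}\Big|=O(\omega\sqrt n\,\ell\Lambda)=O(c_0/K).\]
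Each input from line~\ref{line:small} is orthogonal to the current strategy and has entries at most $6K\gamma\le6c_0$ in absolute value. The squared local norms of these inputs sum to at most $36K^2\gamma^2R\le36c_0^2$. Adding the contributions of the $K$ summands, and taking $c_0$ small enough, completes the induction.

\medskip\noindent\textit{Step 4: the output.} Lemma~\ref{l:pmwu} now shows that $\nu$ is regular. Each segment costs five queries, so \eqref{e:count} gives the query bound. The corrections cancel all the terms $\hat r$, so player $i$'s inputs sum to $\gamma R\sum_kr_i^k(\nu^k)$. Here $\nu^k=\frac1R\sum_j|I_j|\pi(x^{*j})$, with the sum over the segments of $\Gamma^k$. By Lemma~\ref{l:bal}, $\norm{\nu^k-\nu}_1=O(\ell D_k^3)$. By Lemma~\ref{l:pmwu},
\[r_{ia}(\nu)\le\frac B{\gamma R}+\sum_kO(L_k\ell D_k^3)=O(K\sqrt n\,\ell B\delta^3).\qedhere\]
\end{proof}

Every vector indexed by $\mathcal S$ or $\mathcal S_{-i}$ that the algorithm uses is a linear combination of polynomially many tensor products. Only inner products of these vectors are needed, and those factor over the players. The algorithm therefore takes $\mathrm{poly}(n,m,K,R)$ arithmetic operations, counting $\exp$, $\ln$ and square roots.

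\section{Uncoupled Pooled MWU Online Learning Dynamics}

The players run Algorithm~\ref{a:sim} during the first half of the rounds. In the second half they steer the moving average to its output.

\begin{lemma}\label{l:play}
Given a regular $\nu$, one can compute profiles for the last $\lceil T/2\rceil$ rounds such that $\norm{\hat\mu-\nu}_1=O(\ell(\Lambda\beta)^{3/2})$, whatever was played earlier.
\end{lemma}
\begin{proof}
The claim is trivial if $6\Lambda\beta>1$. Otherwise apply Corollary~\ref{c:comp} with $D^2=6\Lambda\beta$, which gives a mixture of at most $1/\beta$ product distributions. For $t=T,T-1,\dots$, assign to round $t$ the profile of largest remaining weight, and subtract $\alpha_t$ from that weight. Just before this step the remaining weights sum to $(1-\beta)^{T-t}$, so the largest is at least $\alpha_t$. After $\lceil T/2\rceil$ steps they sum to at most $e^{-\beta T/2}=T^{-2}$. Hence $\hat\mu$ is within $2T^{-2}$ of the mixture.
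\end{proof}

\begin{theorem}\label{t:public}
If play is public, there are deterministic uncoupled dynamics, using $\mathrm{poly}(n,m,T)$ arithmetic operations, such that in every game $\hat\mu$ is an $\epsilon$-approximate CCE with
\[\epsilon=O\Big(\frac{Vn^{7/2}\log^{5/2}m\,\log^7T}{T^{3/2}}\Big).\]
\end{theorem}
\begin{proof}
Let $1$ denote each player's first action. The game $A_i'(s)=(A_i(s)-A_i(1,s_{-i}))/V$ has magnitude $1$, and its regrets are the original ones divided by $V$. A query to it at $x$ takes two rounds. In the first, the players play $x$. In the second, player $i$ announces $\nabla\Phi(v_i(x)/V)$, from which everyone recovers $v_i'(x)$ by taking logarithms of ratios. So all players can run identical copies of Algorithm~\ref{a:sim}.

Take $K=L_1=1$, $\ell=\lceil4\log_2T\rceil$ and $\delta^2=60\Lambda/T$. The claim is trivial if $\delta>1$. Otherwise $2R\le2T^3<2^\ell$, and the queries take at most $30\Lambda/\delta^2=T/2$ rounds. Theorem~\ref{t:solver} and Lemma~\ref{l:play} give
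\[\epsilon/V=O\big(\sqrt n\,\ell B(\Lambda/T)^{3/2}+\ell(\Lambda\beta)^{3/2}\big).\]
Substituting $B=O(\ell\log m)$ and $\Lambda=O(n^2\ell^3\log m)$ proves the bound.
\end{proof}

Without public play, information travels only along the edges of Definition~\ref{d:block}. A block cannot ask the blocks upstream of it to play a particular profile. We let the upstream blocks cycle through approximations of their own equilibria on a fixed schedule. Finer approximations take longer to cycle through, but Theorem~\ref{t:solver} queries them less often by the same factor.

\begin{theorem}\label{t:main}
There are uncoupled online learning dynamics, in which each player observes only its own payoff vectors, with the following guarantee. In every game, with probability one, $\hat\mu^\otimes$ is an $\epsilon$-approximate CCE with
\[\epsilon=\frac{V\,(n\log(mT))^{O(q)}}{T^{3/2}}.\]
\end{theorem}
\begin{proof}
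Scale so that $V=1$. Let $\ell=(n+4)\lceil\log_2T\rceil$ and $G=\lceil C_0\Lambda\rceil$, for a large absolute constant $C_0$. Then $G=(n\log(mT))^{O(1)}$.

\medskip\noindent\textit{Step 1: communication.} Each player $j$ draws two independent, uniformly random mixed strategies $y_j,y_j'$. No other randomness is used. The players play $y$, and then $(y_j',y_{-j})$ for $j=1,\dots,n$. The difference $v_i(y_j',y_{-j})-v_i(y)$ is a polynomial in $(y,y')$, and it vanishes identically exactly when there is no edge $j\to i$. So with probability one, it is nonzero exactly on the edges, and each player learns its incoming edges.

Suppose $j$ plays $(1-\xi)y_j+\xi y_j'$ while the others play $y_{-j}$. By linearity, every out-neighbor of $j$ recovers $\xi\in[0,1]$. Fix an injective encoding of finite lists of reals into $[0,1]$. A \textit{relay} consists of $n$ sweeps of $n$ rounds, in which the players take turns sending everything they know. After a relay, player $i$ knows whatever was known before it to any player with a path to $i$. After one initial relay, each player therefore knows its own block and the blocks \textit{upstream} of it, meaning the other blocks that have a path to it.

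A \textit{move} is one round of play followed by a relay. The first half of the horizon has room for $T'=\lfloor T/(2n^2+2)\rfloor-2$ moves after this setup. The members of a block can thus run identical copies of a deterministic algorithm. They also know all results obtained upstream.

\medskip\noindent\textit{Step 2: sessions.} Reserve a session of $\lfloor T'/(3n^{|U|})\rfloor$ moves for each $U\subseteq[n]$, in a fixed order of nondecreasing $|U|$. The sessions fit because $\sum_Un^{-|U|}=(1+1/n)^n<3$. Name each block by its least member. A block $C$ works in the session whose set $U$ consists of the names of its upstream blocks $C_1,\dots,C_p$, where $p\le q-1$. These blocks have strictly smaller sets, so they have already finished.

Inductively, each $C_j$ has computed a regular distribution $\nu_{C_j}$ on its own action profiles. Let $\Gamma_C$ be the game among the members of $C$ obtained by averaging their payoffs over $\nu_{C_1}\otimes\dots\otimes\nu_{C_p}$. No other player affects these payoffs. We show that $C$ can compute a regular $G^{O(q)}T^{-3/2}$-approximate CCE $\nu_C$ of $\Gamma_C$.

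\medskip\noindent\textit{Step 3: decomposing $\Gamma_C$.} Apply Corollary~\ref{c:comp} to $\nu_{C_j}$ with $D=1,\frac12,\frac14,\dots$ and take consecutive differences. This gives $\nu_{C_j}=\sum_{k\ge0}\nu_{j,k}$ with $\norm{\nu_{j,k}}_1\le G8^{-k}$. Each $\nu_{j,k}$ is a signed combination of a list of exactly $G4^k$ product distributions, after padding with zero coefficients.

For $k\in\mathbb Z_{\ge0}^p$, let $|k|=\sum_jk_j$, and let $\Gamma^k$ be the game obtained by integrating the payoffs of $C$ against $\bigotimes_j\nu_{j,k_j}$. Then $\Gamma_C=\sum_k\Gamma^k$, and $\Gamma^k$ has magnitude $G^p8^{-|k|}$. When $p=0$ there is a single summand.

Let $J\ge0$ be the largest integer such that $G^{3p+1}4^J$ is at most the length of the session. If there is no such integer, then $T\le G^{O(q)}$ and the theorem is trivial. Otherwise $8^{-J}\le G^{O(q)}T^{-3/2}$. Keep the $K\le(J+1)^p\le G^p$ summands with $|k|\le J$. Every discarded index dominates, coordinatewise, an index with $|k|=J$. So the discarded summands have total magnitude at most $G^pK(8/7)^p8^{-J}$.

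Block $C$ runs Algorithm~\ref{a:sim} on the retained games $\Gamma^k/G^p$, with $\delta=2^{-J}$ and $L_k=8^{-|k|}$. We have $K\le T$ and $R\le T^3$, so $(K+1)R<2^\ell$. By Theorem~\ref{t:solver}, it makes at most $G4^{J-|k|}$ queries to $\Gamma^k$. Its output $\nu_C$ is regular. After we undo the scaling and restore the discarded summands, $\nu_C$ is a $G^{O(q)}8^{-J}$-approximate CCE of $\Gamma_C$.

\medskip\noindent\textit{Step 4: answering the queries.} Deal the moves of session $U$ in rotation to the $K$ retained indices. On the moves dealt to $k$, the blocks named in $U$ cycle lexicographically through all $G^p4^{|k|}$ tuples of entries from the lists of $\nu_{1,k_1},\dots,\nu_{p,k_p}$. The position that a block must play in its own list depends only on $U$, the time and the common parameters. Every finished block named in $U$ can therefore follow the schedule without knowing which other blocks exist.

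To query $\Gamma^k$ at a profile, $C$ holds that profile for $KG^p4^{|k|}$ consecutive moves. It sees every tuple during that time, and it combines the observed payoff vectors with the known signed coefficients. The total number of moves is at most
\[\sum_{|k|\le J}G4^{J-|k|}\cdot KG^p4^{|k|}=K^2G^{p+1}4^J\le G^{3p+1}4^J,\]
so all queries fit in the session. Two blocks working in the same session do not interfere, since neither is upstream of the other.

\medskip\noindent\textit{Step 5: deduction.} For $i\in C$, the vector $r_i(\bigotimes_{C'}\nu_{C'})$ in the original game equals $r_i(\nu_C)$ in $\Gamma_C$. So $\bigotimes_C\nu_C$ is a $G^{O(q)}T^{-3/2}$-approximate CCE. In the last $\lceil T/2\rceil$ rounds, each block applies Lemma~\ref{l:play} to its own $\nu_C$. Then
\[\Big\lVert\hat\mu^\otimes-\bigotimes_C\nu_C\Big\rVert_1=O\big(q\ell(\Lambda\beta)^{3/2}\big)\le G^{O(1)}T^{-3/2},\]
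which completes the proof.
\end{proof}

\section{Conclusion}

The choice of averaging rule, put forward in \cite{PSS} as a way to save logarithms, changes the exponent of convergence in general games. Among rates that are polylogarithmic in the number of actions, the best exponent is $1$ for time-averages and $3/2$ for moving averages. Several questions remain open. We do not know the right dependence on $n$, or whether the exponential dependence on $q$ in Theorem~\ref{t:main} is necessary. We also do not know whether payoff feedback of bounded precision suffices to beat $1/T$, or whether a similar gain is possible for correlated equilibria.

\appendix
\section*{Appendix}

\section{Proof of Lemma~\ref{l:pmwu}}

Call the period during which $\lambda=2^{-e}$ epoch $e$, and let $\Pi=\sum_j\Phi(\theta_j)$. Each epoch starts with $\Pi\le(\ell+1)\ln m$. Since $\exp(u)\le1+u+u^2$ for $|u|\le1$, adding $\lambda g$ to $\theta_0$ raises $\Pi$ by at most $\lambda\ip{p,g}+\lambda^2\norm g_p^2$, where $p$ is the current strategy. By admissibility, these bounds sum to at most $3$ over any interval of an epoch.

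Replacing some of the vectors $\theta_j$ by their mean $\bar\theta$ lowers $\Pi$ by
\[\sum_j\big(\Phi(\theta_j)-\Phi(\bar\theta)-\ip{\nabla\Phi(\bar\theta),\theta_j-\bar\theta}\big)=\sum_j\mathrm{KL}\big(\nabla\Phi(\bar\theta)\,\Vert\,\nabla\Phi(\theta_j)\big)\ge\sum_jH\big(\nabla\Phi(\bar\theta),\nabla\Phi(\theta_j)\big)^2.\]
Hence $\Pi\le B$ at all times.

\medskip\noindent\textit{The sum of the inputs.} Pooling preserves $\sum_j\theta_j$, so this vector is $\lambda$ times the sum of the epoch's inputs. Each of its coordinates is at most $\Pi$. A completed epoch $e$ thus contributes at most $-2^{e+1}B$ to each coordinate of $\sum_sg^s$. The current epoch $e'$ contributes at most $2^{e'}B$. The total is at most $(2-2^{e'})B\le B$. Since $\norm{g^s}_\infty\le1$, a completed epoch $e$ has at least $2^{e+1}$ inputs. So there are at most $\ell$ epochs.

\medskip\noindent\textit{The variation.} Fix an epoch, and let $p_\tau$ be the strategy held at its local time $\tau$. The input that ends the epoch is excluded, since the strategy after it belongs to the next epoch. The vector $\theta_{k+1}$ changes only when $2^k$ divides $\tau$, and it is then set equal to $\theta_0$. So just before such a pooling, $\nabla\Phi(\theta_{k+1})=p_{\tau-2^k}$. Since $\Pi>-2B$ at all the times considered,
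\[\sum_k\ \sum_{\tau>0:\,2^k\mid\tau}H(p_\tau,p_{\tau-2^k})^2\le3B.\]
Every interval of local times splits into at most $2\ell$ dyadic intervals, and non-overlapping intervals use different ones. By the triangle inequality and Cauchy--Schwarz, the variation within an epoch is at most $6\ell B$. In any subsequence, fewer than $\ell$ consecutive pairs lie in different epochs, and each contributes at most $2$. The total is at most $6\ell^2B+2\ell\le8\ell^2B$.\qed

\section{Proof of Lemma~\ref{l:reg}}

Set $\Theta_0=0$. For $1\le p\le N$, let $\Theta'_p=\Theta_p-\Theta_{p-2^k}$, where $2^k$ is the largest power of $2$ dividing $p$. For fixed $k$ the intervals $[p-2^k,p]$ do not overlap. Therefore
\begin{equation}\label{e:dyadic}
\Theta_j=\sum_{p\in P(j)}\Theta'_p,\qquad\sum_p\norm{\Theta'_p}^2\le\ell\Var(0,\Theta_1,\dots,\Theta_N).
\end{equation}
Let $\eta=1/(4\ell D^2)$ and $F=Y_j-M_jU_j$. Then $(\Theta_j-M_j)U_j=F-\xi_j$. Step $j$ changes the potential $\sum_p\norm{M'_p-\Theta'_p}^2$ by
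\[-2\eta\ip{F,F-\xi_j}+\eta^2|P(j)|\,\norm{FU_j^\top}^2\le-\eta\norm F^2+2\eta\ip{F,\xi_j}\le-\frac\eta2\norm F^2+2\eta\norm{\xi_j}^2.\]
The potential is nonnegative, and \eqref{e:dyadic} bounds its initial value. Summing over $j$ proves the lemma.\qed

\section{Proof of Lemma~\ref{l:pair}}

Convexity of $d^2$ gives $d(\bar x,z)\le D$. So the vectors $u_i=\sqrt{x_i}-\sqrt{\bar x_i}$ satisfy $\sum_i\norm{u_i}\le d(x,\bar x)\le2D$.

The vector $\min(x_i-\bar x_i,\bar x_i)$ lies between $-\bar x_i$ and $\bar x_i$, and its entries sum to $-\kappa_i$. Thus $|h_i|\le\bar x_i$ and the entries of $h_i$ sum to zero, so $x^\pm$ are mixed profiles. The inequality $t-2\le2(\sqrt t-1)^2$ gives $\kappa_i\le2\norm{u_i}^2$. Hence
\[\norm{x_i^+-x_i}_1=\norm{h_i-(x_i-\bar x_i)}_1\le4\kappa_i\le8\norm{u_i}^2,\]
which sums to $O(D^2)$. Define
\[\psi(x)=4\sum_{i<j}u_i\otimes u_j\otimes\bigotimes_{k\ne i,j}\sqrt{\bar x_k},\qquad\text{so that}\qquad\norm{\psi(x)}\le2\Big(\sum_i\norm{u_i}\Big)^2\le8D^2.\]

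Let $t$ be one of $x-\bar x$, $h$ and $-h$, and expand $\bigotimes_i(\bar x_i+t_i)$ by degree in $t$. Since $\sum_i\norm{t_i}_1=O(D)$, the terms of degree at least three have total $\ell_1$-norm at most $\sum_{k\ge3}O(D)^k/k!=O(D^3)$. We have $x_i-\bar x_i=2\sqrt{\bar x_i}\odot u_i+u_i^2$. So, up to a sign common to all players, $t_i$ is within $O(\norm{u_i}^2)$ of $2\sqrt{\bar x_i}\odot u_i$ in $\ell_1$. In all three cases, the term of degree two is therefore within $O(D^3)$ of $\sqrt{\mu_{\bar x}}\odot\psi(x)$. By Cauchy--Schwarz and \eqref{e:hell}, replacing $\sqrt{\mu_{\bar x}}$ by $\sqrt{\mu_z}$ costs a further $O(D^3)$.

The terms of degree one cancel in $\pi(x)$ by symmetry, and in $\E\mu$ because $\E(x-\bar x)=0$. Subtracting the two expansions gives the stated estimate. The last claim follows from $\norm{\sqrt{\mu_z}\odot\psi}_1\le\norm\psi$.\qed

\section{Proof of Lemma~\ref{l:bal}}

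Consider the orthogonal sum of $\mathbb R^n$ and one copy of $\mathbb R^{\mathcal S}$ for each positive integer $p<2^\ell$. For $x\in I_j$, let $\Psi_j(x)$ have first component $c^j(x)$, component $\psi(x)$ in each copy $p\in P(j)$, and zeros elsewhere. Then $\norm{\Psi_j(x)}^2=O(\ell D^4)$.

Start from $Z_0=0$. Choose $x^{*j}\in I_j$ to minimize $\ip{Z_{j-1},\Psi_j(x)}$, and set
\[Z_j=Z_{j-1}+|I_j|\big(\Psi_j(x^{*j})-\E_j\Psi_j\big).\]
Each increment has a nonpositive inner product with $Z_{j-1}$. Hence $\norm{Z_N}^2=O(Nw^2\ell D^4)=O(w^2\ell\Lambda D^2)$. The first component of $Z_N$ gives the bound on the scores.

For the $\ell_1$ bound, fix $f:\mathcal S\to[-1,1]$. Let $z^j$ be the first entry of $I_j$, and put $\Theta_j=f\odot\sqrt{\mu_{z^j}}$. By \eqref{e:hell}, $\Var(0,\Theta_1,\dots,\Theta_N)\le1+\Lambda$. Write $Z_N[p]$ for the component of $Z_N$ in copy $p$. Lemma~\ref{l:pair} and \eqref{e:dyadic} give
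\begin{align*}
\sum_j|I_j|\,\ip{f,\pi(x^{*j})-\E_j\mu}&=\sum_p\ip{\Theta'_p,Z_N[p]}+O(NwD^3)\\
&\le\sqrt{\ell(1+\Lambda)}\,\norm{Z_N}+O(w\Lambda D)=O(w\ell\Lambda D).
\end{align*}
The selection rule does not depend on $f$, so taking the maximum over $f$ completes the proof.\qed

\end{document}
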